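\documentclass[reqno]{amsart}

\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Chen's theorem in every positive genus]{Chen's connectivity theorem in every positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Chen's congruence for Markoff graphs implies that a certain space of $\SL_2(\bF_p)$-covers of elliptic curves with one branch point is connected for large primes $p$. We prove connectivity for $\SL_2(\bF_q)$-covers of curves of any positive genus with any prescribed branching, outside two hyperelliptic cases. The prime power $q$ need only exceed an absolute constant. The first step is to classify the orbits on $x^2+y^2+z^2=xyz+k$, $k\neq4$, over $\overline{\bF}_p$ for every $p$. This also gives the exact power of $p$ dividing the size of each component of the Markoff graph over any finite field of characteristic $p\geq5$.
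\end{abstract}

\maketitle

\section{Introduction}

Consider the equation
\begin{equation}\label{eq:markoff}x^2+y^2+z^2=xyz+k.\end{equation}
For $k=0$ it is Markoff's equation with the variables scaled by $3$. Its solutions are permuted by the Vieta involution $(x,y,z)\mapsto(x,y,xy-z)$ and by the two analogous maps. The Markoff graph over a field has the nonzero solutions for $k=0$ as vertices and these involutions as edges. Baragar conjectured that the graph over $\bF_p$ is connected \cite{baragar}. Bourgain, Gamburd, and Sarnak found a component that misses at most $p^{o(1)}$ vertices \cite{BGS}, and Chen ruled out small components.

\begin{theorem}[Chen \cite{chen}]\label{thm:chen}For $p\geq5$, every component of the Markoff graph over $\bF_p$ has size divisible by $p$. Hence the graph is connected for all large $p$.\end{theorem}

Martin gave a short proof of the divisibility \cite{martin}. The word ``large'' was made explicit in \cite{eddy}, and Jabara recently obtained connectivity for all $p\geq 5$ with the help of machine computation \cite{jabara}. For general $k$ and general finite fields, the corresponding conjectures are due to McCullough and Wanderley, who checked them for $q\leq101$ \cite{MW}. Over prime fields they were proved by Martin when $24504480\nmid p^2-1$ \cite{martin2}, and by Chen and Kingsbury-Neuschotz for large $p$ \cite{chen2,KN}. Jiang showed that $p>10^{320}$ suffices \cite{jiang}.

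All of these results concern the once-punctured torus: the solutions of \eqref{eq:markoff} are the triples $(\tr A,\tr B,\tr AB)$ with $A,B\in\SL_2$ and $\tr[A,B]=k-2$. For any surface, the mapping class group orbits of surjections onto a finite group $G$ are the components of a Hurwitz space of $G$-covers. These components are understood when the genus is large in terms of $G$ \cite{DT,CLP}. Our main result has no such restriction.

\begin{theorem}\label{thm:main}There is an absolute constant $q_0$ with the following property. Let $q\geq q_0$ be a prime power and $G=\SL_2(\bF_q)$. Let $\Sigma$ be an oriented surface of genus $g\geq1$ with finitely many punctures. Assign a conjugacy class of $G$ to each puncture, and let $n_0$ be the number of punctures whose class is noncentral. Suppose that
\begin{itemize}
\item $2g+n_0\neq4$, or
\item $(g,n_0)=(1,2)$ and the squared traces of the two noncentral classes are not conjugate over $\bF_p$.
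\end{itemize}
Then any two surjections $\pi_1(\Sigma)\to G$ with the assigned classes at the punctures are equivalent under the pure mapping class group and conjugation in $G$.\end{theorem}

Some hypothesis is needed when $2g+n_0=4$. On the closed surface of genus $2$, the hyperelliptic involution is central and fixes every $\SL_2$-character. It therefore acts on a surjection as conjugation by an element of $\PGL_2(\bF_q)$, whose determinant modulo squares is an invariant of the orbit. For the surjection $(A,B,B,A)$ this invariant is $\det(AB-BA)=2-\tr[A,B]$, which takes both values when $q$ is odd and large. We do not classify the orbits in the excluded cases, we do not treat genus $0$, and we do not compute $q_0$.

The proof needs the once-punctured torus over finite fields of every characteristic. There we obtain a result with no size restriction. Let $\Gamma$ be generated by the Vieta involutions and the coordinate permutations. Call a triple \emph{exceptional} if its $\Gamma$-orbit contains one of
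\[(\sqrt k,0,0),\quad(1,1,0),\quad(1,\sqrt2,0),\quad(1,\varphi,0),\quad(\varphi,1-\varphi,0),\qquad\text{where }\varphi^2=\varphi+1.\]
These are reductions of familiar finite orbits in characteristic $0$, listed in \cite{MW,martin2}.

\begin{theorem}\label{thm:cubic}Let $p$ be any prime and $k\in\overline{\bF}_p\setminus\{4\}$. Two nonexceptional solutions of \eqref{eq:markoff} over $\overline{\bF}_p$ lie in the same $\Gamma$-orbit if and only if they give the same field $\bF_p(x,y,z)$ and the same field $\bF_p(x^2,y^2,z^2,xyz)$.\end{theorem}

For $q>9$, a generating pair of $\SL_2(\bF_q)$ has a nonexceptional triple with both fields equal to $\bF_q$. So the $Q$-Classification Conjecture of \cite{MW} holds for all $q$, and by \cite{martin2} so do the Classification and $T$-Classification Conjectures.

We also get a sharp form of Chen's divisibility. A \emph{sign change} is one of the four maps that negate an even number of coordinates. The \emph{type} of a vertex $P=(x,y,z)$ is the pair $(q,\epsilon)$, where $q=p^m$, $m\geq1$, is least such that $(x^q,y^q,z^q)=\epsilon P$ for a sign change $\epsilon$.

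\begin{corollary}\label{cor:graph}Let $p\geq5$. Two vertices of the Markoff graph over $\overline{\bF}_p$ are connected if and only if they have the same type. The exact power of $p$ dividing the size of the component of type $(p^m,\epsilon)$ is $p^{m/r}$, where $r$ is the product of the odd primes dividing $m$.\end{corollary}

Several ideas come from earlier work. Sums of polynomials over orbits, and their reduction to one variable, are the method of \cite{martin2}. Identities \eqref{eq:edge} and \eqref{eq:vertex} extend the two identities of \cite{martin}. We sum them over a tree as Bowditch did for McShane's identity \cite{bowditch}, and their logarithmic version is essentially in \cite{TWZ}. Jacobi sums entered the Galois action on fundamental groups with Ihara \cite{ihara}; see \cite{furusho} for the hypergeometric case. Passing to a well-chosen Galois conjugate of the cover at a cusp is a step in \cite{chen2}. Section \ref{sec:main} uses the sieve of \cite{BGS} and handle moves like those of \cite{GKM}. The descent to Vieta involutions in Section \ref{sec:cor} is similar to those in \cite{martin2,KN,jiang}.

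\section{Proof of Theorem \ref{thm:cubic}}

Let $K=\overline{\bF}_p$, and let $X$ be the set of solutions over $K$. The letter $q$ denotes a power of $p$. Write $\delta=k-4$ and $\tau=k-2=t+t^{-1}$, and let $N\geq2$ be the order of $t$. Put $z'=xy-z$ and
\[T(x,y,z)=(x,z,xz-y),\qquad T'(x,y,z)=(z,y,yz-x).\]
The group $\Gamma^+=\langle T,T'\rangle$ is the image of the orientation-preserving automorphisms of the free group $F_2$. On the conic $x=\lambda+\lambda^{-1}\neq\pm2$ we use the coordinates
\[y=u+v,\qquad z=\lambda u+\lambda^{-1}v,\qquad uv=\kappa\coloneqq1-\frac{\delta}{x^2-4}.\]
Thus $T$ multiplies $u$ by $\lambda$, and $z\mapsto z'$ swaps $u$ and $v$. If $A=\operatorname{diag}(\lambda,\lambda^{-1})$, then $u$ and $v$ are the diagonal entries of $B$.

We will attach a power series to each invariant function on $X$ and restrict its order of vanishing. In the end, only the orders attained by known invariant functions will remain.

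\subsection{First coordinates}

\begin{lemma}\label{lem:marginal}Let $\mu\colon X\to K$ be $\Gamma^+$-invariant with finite support. If $\mu$ sums to zero on every fiber of $x$, then $\mu=0$.\end{lemma}

\begin{proof}We show that $\sum\mu f=0$ for every polynomial $f$, by induction on the degree. The group $\Gamma^+$ contains the cyclic permutation $T^{-1}T'$, so by \eqref{eq:markoff} we may take $f=x^iy^j$. If $i\geq j\geq1$, then
\[f=x^{i-j}(z+z')^j=x^{i-j}(z^j+z'^j)+(\text{terms of lower degree}),\]
because $zz'=x^2+y^2-k$. Both $x^{i-j}z^j$ and $x^{i-j}z'^j$ are translates of $x^{i-j}y^j$ under $T^{\pm1}$. If $j>i\geq1$, use $T'$. The case $ij=0$ is the hypothesis.\end{proof}

In particular $z\mapsto z'$ preserves each $\Gamma^+$-orbit, so $\Gamma^+$ and $\Gamma$ have the same orbits. For odd $p$, the orbits are also stable under sign changes. Indeed, after a sign change an orbit contains a point where $\lambda$ has even order. A power of $T$ acts there as a nontrivial sign change, and permutations give the other two.

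\subsection{The Galois action}

Let $\langle\theta\rangle$ denote the fractional part and $\|\theta\|$ the distance to $\bZ$. For nonzero $\theta,\alpha\in\bQ/\bZ$, put
\[\eps(\theta,\alpha)=2\langle\theta\rangle-\langle\theta+\alpha\rangle-\langle\theta-\alpha\rangle.\]
This lies in $\{0,-1\}$ if $\langle\theta\rangle<\frac12$ and in $\{0,1\}$ otherwise. For $\theta\neq\pm\alpha$, it is odd in $\theta$ and is nonzero exactly when $\|\theta\|<\|\alpha\|$. For $\theta=\pm\alpha$, it is nonzero exactly when $\langle\theta\rangle\geq\frac12$.

Let $1\neq\rho\in K^\times$. Each injective homomorphism $\iota\colon K^\times\to\bQ/\bZ$ gives angles $\theta=\iota(\rho)$ and $\alpha=\iota(t)$, a periodic sequence of \emph{digits} $\eps_i=\eps(p^i\theta,p^i\alpha)$, and a real number
\[\xi=\sum_{i\geq0}\eps_ip^{-i-1}.\]
We say $\rho$ \emph{blocks} an integer $m$ if $m\xi\notin\bZ$ for some $\iota$. By trying $\frac12-\frac1{2N}$, $\frac12-\frac1N$, and $\frac12-\frac2N$, we see that
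\begin{equation}\label{eq:third}\text{some $\alpha$ of order $N$ has $\tfrac13<\|\alpha\|<\tfrac12$, unless $N\in\{2,3,4,6,10\}$.}\end{equation}

\begin{proposition}\label{prop:galois}Let $\cO\subset X$ be an orbit.
\begin{enumerate}
\item[(a)] If $\lambda^m=1$, $\lambda\neq\pm1$, and $\lambda^2$ blocks $m$, then $u^m$ sums to zero over the points of $\cO$ with $x=\lambda+\lambda^{-1}$.
\item[(b)] If $p=3$ and $N\notin\{2,4,10\}$, then $y^2$ sums to zero over the points of $\cO$ with $x=2$.
\end{enumerate}\end{proposition}

\begin{proof}Let $\sa,\sbb$ generate $F_2$, and put $\sa'=\sbb\sa^{-1}\sbb^{-1}$. The closure $\Pi$ of $\langle\sa,\sa'\rangle$ in $\widehat F_2$ is the geometric fundamental group of $U=\mathbb A^1\setminus\{0,1\}$, with $\sa$ and $\sa'$ generating inertia at $0$ and $1$. We use the Galois action on the fundamental group of the punctured Tate curve \cite{IN,nakamura}. Each $\sigma\in\operatorname{Gal}(\overline\bQ/\bQ)$ is represented by an automorphism $\sigma_*$ of $\widehat F_2$ that preserves $\Pi$ and induces on it the usual outer action of $\sigma$. Since $\sigma_*$ comes from the arithmetic fundamental group of the moduli stack of elliptic curves, it normalizes the closure of the mapping class group in $\operatorname{Out}(\widehat F_2)$.

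Choose a finite field over which $\cO$ is defined. Let $M$ be divisible by the order of every element of its quadratic extension, let $L=\bQ(\zeta_M)$, and let $\sigma$ fix $L$. Points of $X$ are classes of irreducible representations, and $\sigma_*$ raises the classes of $\sa$ and $\sa\sa'=[\sa,\sbb]$ to a power that is $1$ mod $M$. So $\sigma$ permutes the points over our finite field, sends orbits to orbits, and fixes $x$. Lemma \ref{lem:marginal} now gives
\begin{equation}\label{eq:stable}\sigma\cO=\cO.\end{equation}

\emph{The action on $u$.} We compute it for a lift to characteristic $0$. Let $\varrho\colon(\sa,\sbb)\mapsto(A,B)$ be a representation in $\SL_2(\overline\bQ_p)$ with integral traces. Suppose that $A=\operatorname{diag}(\lambda,\lambda^{-1})$, that $\lambda$ and $t$ are $M$-th roots of unity with $\rho=\lambda^2\neq1$ and $t\neq1$, and that $u\neq0$. Twist $\varrho|_\Pi$ by the character $\sa\mapsto\lambda^{-1}$, $\sa'\mapsto\lambda$ to get a local system $\mathcal V$. Its inertia invariants at $0$ and $1$ are spanned by $e_1$ and $Be_1$, and the other eigenvalues there are $\rho^{-1}$ and $\rho$. We will descend $\mathcal V$ to $U_L$. Galois then acts on the two lines by characters $\psi_0$ and $\psi_1$, and we put $\psi=\psi_0/\psi_1$.

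Lift $\sigma$ to $\tilde\sigma$ in the decomposition group at $0$, and choose $f\in\Pi$ with $f\tilde\sigma$ in the decomposition group at $1$. We may assume that $\sigma_*$ is conjugation by $\tilde\sigma$ on $\Pi$. Then $\sigma_*\sa=\sa^\chi$ and $\sigma_*\sa'=f^{-1}\sa'^\chi f$, with $\chi$ the cyclotomic character. The closure of $\langle\sa\rangle$ is its own centralizer, so $\sigma_*\sbb=f^{-1}\sbb\sa^e$ for some $e\in\widehat\bZ$. Now $\tilde\sigma$ acts diagonally on $\mathcal V$ and scales $e_1$ by $\psi_0$, while $f\tilde\sigma$ scales $Be_1$ by $\psi_1$. Taking the first coordinate of $\varrho(\sigma_*\sbb)e_1$ shows that
\begin{equation}\label{eq:mult}\sigma\text{ multiplies $u$ by }\psi(\sigma)\lambda^j,\text{ for an integer $j$ independent of $u$.}\end{equation}

Let $\cL_\beta$ be the Kummer sheaf with monodromy $\beta$. If $\rho\neq t^{\pm1}$, then $\mathcal V$ is irreducible and is determined by its local eigenvalues. It is therefore the Gauss hypergeometric sheaf, whose stalk at $s$ is
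\[H^1_c\big(\mathbb A^1_w,\ \cL_{1/(\rho t)}(w)\otimes\cL_{\rho/t}(1-w)\otimes\cL_t(s-w)\big).\]
This is a middle convolution \cite{katz}. It is defined over $L$, and its stalks at $0$ and $1$ are the inertia invariants. By the trace formula, $\psi$ sends Frobenius elements to the ratio of Jacobi sums $J(1/\rho,\rho/t)/J(1/(\rho t),\rho)$, times the value of a residue symbol at $-1$.

If $\rho=t^{\pm1}$, then $v=0$ and $\mathcal V$ is a nonsplit extension of $\cL_{1/\rho}(s)$ by $\cL_\rho(1-s)$. The space $H=H^1(U_{\overline L},\cL_\rho(s(1-s)))$ of extensions has dimension $1$. So $\mathcal V$ descends to the universal extension, whose quotient is $\cL_{1/\rho}(s)\otimes H$. Here $\psi_0=1$ and $\psi_1$ is the character of $H$. That character is given by $-J(\rho,\rho)$, or by the norm if $\rho=-1$.

For $w\in L^\times$ prime to $pM$, let $\sigma_w$ be the product of Frobenius elements given by the ideal $(w)$. In both cases, the theorems of Stickelberger and Weil \cite{weil} give
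\begin{equation}\label{eq:weil}\psi(\sigma_w)^{\pm1}=\zeta_w\prod_{c\in(\bZ/M)^\times}\gamma_c^{-1}(w)^{\eps(c\theta,c\alpha)}.\end{equation}
Here $\gamma_c(\zeta_M)=\zeta_M^c$, and $\theta,\alpha$ are the images of $\rho,t$ under an isomorphism from the $M$-th roots of unity to $\frac1M\bZ/\bZ$. The factor $\zeta_w\in L$ is a root of unity, equal to $1$ if $w\equiv1\bmod M^2$. Conjugating $w$ lets us use any such isomorphism. Let $\mathfrak p$ be the prime of $L$ given by $L\subset\overline\bQ_p$.

(a) Take $M$ prime to $p$ and use Teichm\"uller lifts of $\lambda$ and $t$. Choose $w\equiv1$ modulo $M^2$ and modulo the primes over $p$ other than $\mathfrak p$, and such that $w$ generates the multiplicative group of the residue field $\bF_{p^d}$ at $\mathfrak p$. Modulo $\mathfrak p$, the right side of \eqref{eq:weil} is a conjugate of $w^{(p^d-1)\xi}$. So $\psi(\sigma_w)^m\not\equiv1$ if $m\xi\notin\bZ$. By \eqref{eq:stable} and \eqref{eq:mult}, our sum is unchanged when multiplied by $\psi(\sigma_w)^m$, so it vanishes.

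(b) Take $M=3M'$ with $3\nmid M'$, and lift $x=2$ to $x=-1$, so that $\lambda$ has order $3$. Choose $w\equiv1+a(\lambda-1)\bmod\mathfrak p^2$, with $w\equiv1$ modulo the squares of the other primes over $3$. Take $w$ to be a $2M'$-th power, so that $\zeta_w$ is a power of $\lambda$. Then the multiplier in \eqref{eq:mult} is $1+\beta(\lambda-1)$ modulo $\mathfrak p^2$, where
\[\beta\in\bF_3\pm\sum_{i\bmod d}|\eps(\tfrac13,3^i\alpha)|\,a^{3^{-i}}.\]
For $\alpha$ as in \eqref{eq:third}, the coefficients are not all equal, since tripling moves $\alpha$ away from $\frac12$. So some $a\in\bF_{3^d}$ gives $\beta\notin\bF_3$. Since $u=(\lambda z-y)/(\lambda^2-1)$, the reduced action adds $\beta(z-y)$ to both $y$ and $z$. The map $T$ adds $z-y$, which is nonzero. Our points therefore split into cosets of additive groups of order $9$, and $y^2$ sums to zero on each coset.\end{proof}

\subsection{A series attached to an invariant function}

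Let $V$ be the space of finitely supported $\Gamma$-invariant functions $\mu\colon X\to K$. With sums over $(a,b,c)\in X$ weighted by $\mu$, put $c_0=\sum\mu$ and
\[E(x,y,z)=\sum\frac{\mu\cdot(z-c)}{(x-a)(y-b)},\qquad f(x)=\sum\frac{\mu\cdot a}{x-a}.\]
By invariance we may replace $c$ by $c'=ab-c$ in $E$. On the surface we have
\begin{align}E(x,y,z)+E(x,y,z')&=c_0+f(x)+f(y),\label{eq:edge}\\E(x,y,z)+E(y,z,x)+E(z,x,y)&=c_0+f(x)+f(y)+f(z).\label{eq:vertex}\end{align}
The first follows from $z+z'-c-c'=xy-ab$. For the second, expand \eqref{eq:markoff} about $(a,b,c)$ to get
\[\sum_{\rm cyc}(z-c)(z-c')=(x-a)(y-b)(z-c)+\sum_{\rm cyc}c(x-a)(y-b).\]
When $\mu$ is the indicator of the origin, $E=z/(xy)$ and these are Martin's identities.

For $y$ near $\infty$, let $\lambda_y$ be the large root of $\lambda_y+\lambda_y^{-1}=y$. Put $g(y)=\lambda_y^{-1}\sum\mu/(y-a)$ and
\begin{equation}\label{eq:h}h(y)=f(y)-2g(y)=\sum\mu\,\frac{\lambda_y-\lambda_y^{-1}}{y-a}-c_0=\sum_{j\geq1}c_j\lambda_y^{-j}=\sum_{j\geq1}h_jy^{-j},\end{equation}
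where $c_j=\sum\mu\cdot(\lambda_a^j+\lambda_a^{-j})$ and $\lambda_a+\lambda_a^{-1}=a$. For odd $p$, the series $h$ is even.

The map $\mu\mapsto dh$ is injective. Indeed, $h$ has a simple pole over each $a\neq\pm2$ whose fiber has nonzero sum. The fibers $x=\pm2$ have sum zero, since the $T$-orbits there have length divisible by $p$. Now apply Lemma \ref{lem:marginal}.

For $p\geq5$ and $k\neq0$, we also need the differential
\[\omega_0=\dlog\frac{1-t\lambda_y^{-2}}{1-t^{-1}\lambda_y^{-2}}=2\sum_{j\geq1}(t^j-t^{-j})\lambda_y^{-2j}\frac{d\lambda_y}{\lambda_y}.\]
The \emph{index} of a nonzero differential $\omega=\sum e_jy^{-j}\,dy/y$ is the least $j$ with $e_j\neq0$. The term in $\lambda_y^{-2p}$ is nonzero in $\omega_0$ and zero in $dh$. So $dh+\gamma\omega_0$ has index at most $2p$ if $\gamma\neq0$.

Now view $x,y,z$ as elements of $K(\lambda)((u^{-1}))$. The \emph{descendants} of the pair $(y,z)$ in the triple $(y,z,x)$ are $w=yz-x$, together with the descendants of $(y,w)$ and of $(z,w)$ in the triple $(y,z,w)$. Only finitely many have a given degree in $u$. All have degree at least $3$ except
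\begin{equation}\label{eq:w}yz-x=\lambda u^2+\beta+\kappa^2/(\lambda u^2),\qquad\beta=-\delta x/(x^2-4).\end{equation}
With sums over the descendants $w$, define $\Phi_m,\Psi_m\in K[\lambda^{\pm1},\kappa]$ by
\[h(z)+\sum_wh(w)=\sum_{m\geq1}\Phi_mu^{-m},\qquad z^*\omega+\sum_ww^*\omega=\sum_{m\geq1}\Psi_mu^{-m}\frac{du}u.\]

\begin{proposition}\label{prop:poles}Let $\lambda_0^m=1$ and $\lambda_0\neq\pm1$.
\begin{enumerate}
\item[(a)] The function $\Phi_m/(\lambda^{-m}-1)$ has at most a simple pole at $\lambda_0$. It has no pole there if $\mu u^m$ sums to zero on the fiber $x=\lambda_0+\lambda_0^{-1}$.
\item[(b)] Let $\omega=dh+\gamma\omega_0$. If $p\nmid m$ and $\lambda_0^2$ blocks $m$, then $\Psi_m(\lambda_0)=0$.
\end{enumerate}\end{proposition}

\begin{proof}Identities \eqref{eq:edge} and \eqref{eq:vertex} give
\begin{equation}\label{eq:rec}E(y,z,x)=E(y,w,z)+E(z,w,y)-f(w),\qquad w=yz-x.\end{equation}
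So $R(y,z)=E(y,z,x)-g(y)-g(z)$ satisfies $R(y,z)=R(y,w)+R(z,w)-h(w)$. Consider a later triple $(y_1,z_1,x_1)$, with degrees $b\leq b'$ and $b'-b$. The ratio $r=x_1/z_1$ satisfies $r^2-y_1r+1=(k-y_1^2)/z_1^2$, so $r=\lambda_{y_1}^{-1}+O(u^{-b'})$. Hence $R(y_1,z_1)=O(u^{-b'})$, and it follows that $R(y,z)=-\sum_wh(w)$.

Put $Y(u)=E(x,y,z')-g(y)$, so that $Y(\lambda u)=E(x,z,y)-g(z)$. Applying \eqref{eq:rec} to $(x,y,z')$ gives
\begin{equation}\label{eq:Y}Y(\lambda u)-Y(u)=h(z)+\sum_wh(w).\end{equation}
Thus $\Phi_m/(\lambda^{-m}-1)$ is the coefficient of $u^{-m}$ in $Y$. Its pole at $\lambda_0$ comes only from the factor $1/(x-a)$ in $E$. On the fiber, a point $(a,b,c)$ with coordinate $u_0$ has
\[\frac{z'-c}{y-b}=\lambda_0^{-1}-(\lambda_0-\lambda_0^{-1})\sum_{m\geq1}u_0^mu^{-m}.\]
This proves (a). For $\omega=dh$ we have $\Psi_m=-m\Phi_m$, so (b) follows from Proposition \ref{prop:galois}.

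For $\omega_0$, direct expansion using $(1+t)^2=tk$ gives
\[(z-tz')(z'-tz)=-t(x^2-k)(y^2-k),\qquad\prod_{\rm cyc}(z-tz')=t^2\prod_{\rm cyc}(x^2-k).\]
So \eqref{eq:edge} and \eqref{eq:vertex} hold with $E=\dlog(z-tz')$, $f=\dlog(x^2-k)$, and $c_0=0$. Take $g(y)=\dlog(\lambda_y-t^{-1}\lambda_y^{-1})$. Then $f-2g=\omega_0$, and the estimate for $r$ again shows that $R\to0$. Hence \eqref{eq:Y} holds with $\omega_0$ in place of $h$. This time the coefficients of $Y$ are regular at $\lambda_0$, because
\[z'-tz=(\lambda^{-1}-t\lambda)u\Big(1-\frac{(\lambda^2-t)^2}{t(\lambda^2-1)^2u^2}\Big).\qedhere\]
\end{proof}

\subsection{The index of $dh$}

\begin{proposition}\label{prop:index}Let $0\neq\mu\in V$, and let $n$ be the index of $dh$. If $p=2$, then $n=q-1$ for some $q$. If $p$ is odd, then $n=2q-2$, or $n=q-s$ with $0<s<p$ odd, or else $p\geq5$ and $n\in\{2p+2,3p-1\}$.\end{proposition}

\begin{proof}Here $n$ is the least $j$ prime to $p$ with $h_j\neq0$. Put
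\[Q_m(\kappa)=\sum_{j+2i=m,\ p\nmid j}h_j\binom{-j}i\kappa^i.\]
The terms of $h$ with $p\mid j$ are $p$-th powers. Write $\doteq$ for equality when $p\nmid m$ and for equality of $\lambda$-derivatives when $p\mid m$. Then $\Phi_m\doteq\lambda^{-m}Q_m(\kappa)$ for $m<2n$. If $p\mid n+1$ and $n\geq3$, then \eqref{eq:w} gives
\begin{equation}\label{eq:second}\Phi_m\doteq\lambda^{-m}Q_m(\kappa)+\lambda^{-m/2}h_n\beta\qquad\text{for }m=2n+2.\end{equation}
If $p^e\mid m$, then Proposition \ref{prop:poles}(a) shows that
\begin{equation}\label{eq:vanish}\Phi_m'\text{ vanishes to order at least $p^e-2$ at each $m$-th root of unity }\lambda_0\neq\pm1.\end{equation}

If $p=2$, then $\kappa$ is a square in $K(\lambda)$, and $\beta'$ has no zero with $\lambda\neq0,1$. For $n\geq3$, \eqref{eq:second} and \eqref{eq:vanish} force $2n+2$ to be a power of $2$. This settles $p=2$.

Now let $p$ be odd, so that $n$ is even. We may assume $n\geq4$. Let $s\in[1,p-1]$ be the residue of $-n$. The only zeros of $\kappa'$ with $\lambda\neq0$ are simple zeros at $\lambda^2=-1$. So \eqref{eq:vanish} has the following consequence.
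\begin{itemize}
\item[$(*)$] Let $m<2n$ be a multiple of $2p$ that is not twice a power of $p$. If $Q_m'$ is nonzero of degree $d\leq\frac{p-3}2$, then $m=4p$ and $d=\frac{p-3}2$.
\end{itemize}

We also need a condition at $\lambda=1$, where all orders below are taken. Expand $E(x,y,z)-E(x,y,z')=\sum_{m\geq0}F_mu^{-m}$. By \eqref{eq:edge} this series equals $c_0+f(x)+h(y)-2Y$, so
\[F_m\doteq Q_m(\kappa)\frac{\lambda^m+1}{\lambda^m-1}\qquad(0<m<2n).\]
On the other hand, $z-z'=(\lambda-\lambda^{-1})(u-v)$ and $(u-v)/(y-b)=1+\sum_{m\geq1}D_m(b)u^{-m}$, where $D_m$ is the polynomial with $D_m(u+v)=u^m+v^m$. Hence for even $j$,
\[\gamma_j\coloneqq\sum_{i\leq j/2}\binom ji\kappa^iF_{j-2i}=(\lambda-\lambda^{-1})\sum\frac{\mu\cdot b^j}{x-a}\]
has order at least $-1$. As $\kappa$ has order $-2$, the functions $f_m=(\kappa^{-m/2}F_m)'$ satisfy
\begin{equation}\label{eq:par}\operatorname{ord}\sum_{i\leq j/2}\binom jif_{j-2i}\geq j-2.\end{equation}
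If $s\geq3$, then
\begin{equation}\label{eq:lead}(n+2)\kappa F_n+F_{n+2}\sim\frac{8(n+1)h_n}{n(n+2)}\cdot\frac\kappa{\lambda-1}\end{equation}
has order $-3$. We use Lucas's theorem freely.

\emph{Case $s\geq4$ even.} Here $\binom{n+2}i=0$ whenever $p\mid n+2-2i$. So \eqref{eq:lead} equals $\gamma_{n+2}$, a contradiction.

\emph{Case $s=2$.} By $(*)$ with $m=n+2$, either $n=2q-2$ or $(p,n)=(3,10)$. In the latter case, \eqref{eq:par} with $j=8$ and $j=18$ shows that $f_0$ and $f_{18}$ have order at least $6$. But $Q_{18}'$ has degree $3$, so $f_{18}$ has order $0$.

\emph{Case $s\geq3$ odd.} Write $n+s=rp^e$ with $r$ odd and prime to $p$, and suppose that $r\geq3$. We have $f_m=0$ for $0<m<n$, and $p\nmid n-1$. So \eqref{eq:par} with $j=n+2$ and \eqref{eq:lead} show that $f_0$ has order $n-2$ and that $\binom{n+2}{n/2+1}\neq0$. Then $\binom{r-1}{(r-1)/2}\neq0$, and therefore
\[(r+1)\binom{r+1}{(r+1)/2}=4r\binom{r-1}{(r-1)/2}\neq0.\]
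Take $j=m=(r+1)p^e<2n$ in \eqref{eq:par}. Only $f_0$ and $f_m$ appear, so $f_m$ has order $n-2$. This order also equals $m-2\deg Q_m'-3-p^e$, so $\deg Q_m'=\frac{s-1}2$. By $(*)$, $n=2p+2$.

\emph{Case $s=1$.} We may assume $n>4p$, since otherwise $n$ is $p-1$ or $3p-1$. We claim that $\deg Q_m\leq\frac{p-1}2$ for every multiple $m\leq2n+2$ of $2p$. Write a term of $h$ as $y^{-j}=y^{s'}y^{-m'}$, with $p\mid m'$ and $0<s'<p$. It contributes to $Q_m$ only through the constant term of $(u+v)^{s'}$. That term is $0$ for odd $s'$ and $\binom{s'}{s'/2}\kappa^{s'/2}$ for even $s'$. If $m'$ is twice a power of $p$, then $y^{-j}$ contributes only when $m'\mid m$, which in our range means $m=m'$. For the other multiples $m'<2n$ of $2p$, induction and $(*)$ show that $h_j=0$. The claim follows.

Now let $m=2n+2=2rp^e$ with $p\nmid r$. The function $Z(x)=Q_m(\kappa)+h_n\beta$ has poles only at $\pm2$, of order at most $\frac{p-1}2$. Its odd part has nonzero derivative, so $dZ$ is nonzero and has at most $p-1$ zeros. By \eqref{eq:second} and \eqref{eq:vanish}, $dZ$ vanishes to order at least $p^e-2$ at the $\frac{r-1}2$ values of $x$ with $\lambda^r=1\neq\lambda$. Thus $r=1$ or $(p^e,r)=(3,5)$. In the latter case $Z=a_0+a_1/(x-2)+a_2/(x+2)$, whose two critical points have product $4$. They should be the roots of $x^2+x-1$, but $4\neq-1$.\end{proof}

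\subsection{Three lemmas on digits}

Call $\rho$ \emph{active} if it has a nonzero digit for some $\iota$. A \emph{pair} means a set $\{\rho,\rho^{-1}\}$.

\begin{lemma}\label{lem:active}Let $\rho$ be inactive of order $d\geq3$. Then $d=3$ and $N\in\{4,6,10\}$, or $d\in\{4,5\}$ and $N=6$, or $(d,N)=(5,10)$. In the last case, the other pair of order $5$ is active.\end{lemma}

\begin{proof}We have $\|\alpha\|<\|\theta\|$ for every $\iota$. For $d=3$, use \eqref{eq:third}. In general $2\cos2\pi\alpha-2\cos2\pi\theta$ is a totally positive algebraic integer, so its conjugates have mean at least $1$. The mean of the primitive $j$-th roots of unity is the M\"obius function at $j$ divided by Euler's function at $j$. For $d\geq4$, this forces $N=6$ or $(d,N)=(5,10)$. If $N=6$, then $\frac16<\frac1d$. If $N=10$, then $\alpha=\frac3{10}$ forces $\theta=\pm\frac25$.\end{proof}

Call $m$ \emph{resonant} if $m\sum\eps_ip^{-i-1}\in\bZ$ for some nonzero periodic sequence in $\{0,\pm1\}$. If $m$ is not resonant, then every active $\rho$ blocks it.

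\begin{lemma}\label{lem:resonant}Let $p\geq5$. An even resonant $m<4p-4$ is a multiple of $p-1$ or $p+1$, and the digits are then constant or alternating, respectively. If $3\leq s\leq p-2$, then $q-s$ is not resonant.\end{lemma}

\begin{proof}Let $\xi_i$ be the sum attached to the sequence shifted by $i$. The nonzero integers $a_i=m\xi_i$ satisfy $a_{i+1}=pa_i-m\eps_i$. If $m<4p-4$, then $|a_i|\leq3$, so no digit is zero. The $|a_i|$ have equal parity and lie within $\frac35$ of $m/p$, so they are equal. Hence $m=|a_0|(p\mp1)$.

For $m=p^e-s$, we may assume $\eps_0=1$, so that $\frac{p-2}{p(p-1)}\leq\xi_0\leq\frac1{p-1}$. We need $s\xi_0\equiv\xi_e\bmod1$, where $|\xi_e|\leq\frac1{p-1}$. This forces $\xi_0=\frac1{p-1}=-\xi_e$. But the first equality says that every digit is $1$.\end{proof}

\begin{lemma}\label{lem:field}Let $\nu\geq3$, and suppose $q\in\{\nu+1,2\nu+1\}$ or $(q,\nu)=(5,3)$. If no $\nu$-th root of unity $\rho\neq1$ blocks $2\nu$, then $k\in\bF_q$ or $(q,\nu,N)\in\{(7,3,10),(5,4,24)\}$.\end{lemma}

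\begin{proof}Suppose $k\notin\bF_q$, that is, $q\not\equiv\pm1\bmod N$. Since $q\equiv\pm1\bmod\nu$, we have $N\nmid\nu$. Write $q=p^e$. The numbers $d_i=\eps_{i+e}\mp\eps_i$ lie in $\{0,\pm1\}$. The sum $\sum d_ip^{-i-1}\equiv(q\mp1)\xi$ lies in $\frac12\bZ$, and so do its shifts. For $p\geq5$ this forces every $d_i=0$. For $p\leq3$ it forces the $d_i$ to be equal, and they sum to zero over a period. Hence, for every $\alpha$ of order $N$, no multiple of $1/\nu$ separates $\|\alpha\|$ from $\|q\alpha\|$.

Write $\|q/N\|=s/N$, where $s\geq2$. Then $N>s\nu$, and $\|s^j/N\|<1/\nu$ for all $j$. Taking the first $j$ with $s^j/N>1/\nu$ shows that $s\geq\nu$. If $s\neq q$, then $N=q+s$ and $q>\nu(\nu-1)$, which leaves only $(7,3,10)$. So let $s=q$, whence $N>q\nu$. If $q=\nu+1\geq7$ is odd, we may replace $\nu$ by $\nu/2$. Put $R=N/(q\nu)>1$. No integer prime to $N$ lies in
\[I=[R,(\nu-1)R]\cup[(\nu+1)R,\min(2\nu-1,q)R].\]
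Every prime less than $\nu$ has a power in $I$, so it divides $N$. Thus $p\geq\nu$ and $q=p$.

Suppose $R>p$. If $R\geq8.5$, then $[R,2R]$ contains three primes \cite{ramanujan}, and their product exceeds $N$. Otherwise $p\leq7$, $N<179$, and $6\mid N$ because $9\in I$. For $R\geq5.5$, $N$ is also divisible by $11$ and by $7$ or $13$, which is impossible. For $5<R<5.5$, $N$ is divisible by $42$ and equals $15R$ or $20R$, which is also impossible.

So $R\leq p$, and $p\notin I$ gives $q\nu<N<q^2\nu/(\nu-1)$. For $q\geq29$, the product of the primes less than $\nu$ exceeds this bound. For $(q,\nu)=(5,4)$, only $N=24$ remains. The table covers all other remaining $N$, and gives in parentheses an element of $I$ prime to $N$.
\[\begin{array}{c|l}q&N\\\hline
5&16,18\ (5);\quad22,24,26\ (7);\quad28,32,34\ (3);\quad36\ (11)\\
7&22,24,26,72\ (5);\ \ 30\text{--}36\ (7);\ \ 38\text{--}46\ (3);\ \ 48\text{--}54\ (11);\ \ 58\text{--}68\ (13)\\
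11&60,120,150\ (7);\quad90\ (11);\quad\text{the other multiples of }6\ (5)\\
13&90\ (11);\quad120,150,180\ (7)\\
17,19&210\ (17)\\
23&420\ (11)\end{array}\]
Each entry gives a contradiction.\end{proof}

\subsection{The known invariant functions}

We call the following elements of $V$ \emph{standard}.

For $k\in\bF_q$, let $X_q$ be the indicator of $X\cap\bF_q^3$. For odd $p$, also let $Y_q(P)$ count the sign changes $\epsilon$ with $(x^q,y^q,z^q)=\epsilon P$. Modulo $p$, a fiber with $x\neq\pm2$ has $-1$ points if it is split and $1$ point if not. So $X_q$ has $c_j=1_{q-1\mid j}+1_{q+1\mid j}$, and $Y_q$ has $c_j=4(1_{2q-2\mid j}+1_{2q+2\mid j})$. Their indices are $q-1$ and $2q-2$.

We also take the indicator $\Delta$ of the orbit of $(\sqrt k,0,0)$. It has index $1$ if $p=2$, and index $2$ if $p=3$ or $k=0$. Finally, for $N\in\{4,6,10\}$ we take the reductions, with multiplicity, of the other exceptional orbits in characteristic $0$, named by their sizes. The table lists $(c_2,2c_4,3c_6,\dots)$ up to a scalar, and the corresponding coefficients of $\omega_0$. In the row for $\Delta$ we assume $p$ odd and $k\neq0$.
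\[\begin{array}{c|c|l|l}&N&\text{values of $x^2$ (how many points)}&\text{coefficients}\\\hline
\omega_0&&&(1,\tau,\tau^2-1,\tau^3-2\tau)\\
\Delta&&0\,(4),\ k\,(2)&(\tau-4,\ 2\tau^2+4,\ 3\tau^3-9\tau-12,\\
&&&\quad4\tau^4-16\tau^2+24)\\
\cO_{16}&4&0\,(4),\ 1\,(12)&(-5,-2,12)\\
\cO_{36}&6&0\,(8),\ 1\,(12),\ 2\,(16)&(-7,-14,6,36)\\
\cO_{72}&6&0\,(8),\ 1\,(24),\ \varphi^{\pm2}\,(20\text{ each})&(-15,-14,9,-28)\\
\cO_{40}&10&0\,(8),\ 1\,(12),\ \tau^2\,(20)&(5\tau-12,\ 2-10\tau,\ 6-15\tau)\end{array}\]
The leading minor of $\omega_0,\Delta$ is $k^2$. Adding $\cO_{16}$, $\cO_{36}$, or $\cO_{40}$ gives leading minor $-4$, $-24$, or $-k^2\tau^6$. Adding both $\cO_{36}$ and $\cO_{72}$ gives $-132$. The leading minor of $\Delta,\cO_{36},\cO_{72}$ is $1980$. That of $\Delta,\cO_{40}$ is $\tau k^2$ when $p=3$.

\begin{proposition}\label{prop:span}The standard functions span $V$.\end{proposition}

\begin{proof}Let $W$ be spanned by the differentials $dh$ of the standard functions, together with $\omega_0$ if $p\geq5$, $k\neq0$, and $(p,N)\neq(7,6)$. Call $n$ \emph{attained} if it is the index of an element of $W$. By the minors above, the following are attained for $p\geq5$:
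\[2;\qquad4\text{ if }k\neq0;\qquad6\text{ if }N\in\{4,6,10\};\qquad8\text{ if }N=6\text{ and }p\neq7,11.\]
Let $\mu\in V$ and $0\neq\omega\in dh+W$. We claim that the index $n$ of $\omega$ is attained.

For $m<2n$, we have
\[\lambda^m\Psi_m=\sum_{j+2i=m}e_jb_{j,i}\kappa^i,\qquad\text{where }\sum_ib_{j,i}\kappa^i=(1-\kappa)(1+\kappa)^{-j-1}.\]
In particular $b_{j,1}=-(j+2)$, $b_{j,2}=\frac12(j+1)(j+4)$, and $b_{j,3}=-\frac16(j+1)(j+2)(j+6)$. Let $p\nmid m$. By Proposition \ref{prop:poles}(b), this polynomial in $\kappa$ vanishes at $1-\delta/(\rho+\rho^{-1}-2)$ whenever $\rho=\lambda^2$ blocks $m$ and $\lambda^m=1$. Distinct pairs give distinct roots. In particular, if $p\nmid n$, then no such $\rho$ blocks $n$. Suppose now that $n$ is not attained.

\emph{Suppose $p\leq3$.} By Proposition \ref{prop:index} and Lemma \ref{lem:field}, only $(p,n)=(3,4)$ is possible. This index is attained if $N\in\{2,4,10\}$. Otherwise Proposition \ref{prop:galois}(b) shows that $\gamma_2=2\kappa F_0$ vanishes at $\lambda=1$, so $f_0$ has order at least $2$. But $f_6$ has order $0$, contrary to \eqref{eq:par} with $j=6$. From now on, $p\geq5$.

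\emph{Suppose $n=2p$ or $2p+2$.} For $m=2p+4$, the polynomial has degree $2$ or $1$. There are at least three pairs of order $p+2$, and all are active. If $p\neq7$, they block $m$ because $m$ is not resonant. If $p=7$, they block $m$ because their nonzero digit sequences are not constant: $\theta,7\theta,49\theta$ are equally spaced on the circle. So there are too many roots.

\emph{Suppose $n\geq12$ otherwise.} Then $p\nmid n$, and $n$ is resonant by Lemma \ref{lem:active}. Either $n\leq2p$ or Proposition \ref{prop:index} applies. So Lemma \ref{lem:resonant} leaves $n\in\{q-1,2q-2,p+1\}$. The first two are attained by Lemma \ref{lem:field}. For $n=p+1$, the nonresonant value $m=p+3$ gives a linear polynomial with two roots.

\emph{Suppose $n=4$.} Then $k=0$, and $\rho=-1$ has $\xi=1/(p-1)$. So $p=5$, and $X_5$ attains $n$.

\emph{Suppose $n=6$.} Then $N\notin\{4,6,10\}$, so $6$ is resonant and $p\in\{5,7\}$. By Lemma \ref{lem:field}, $k\in\bF_p$. This leaves $p=5$ and $N\in\{2,3\}$. For $N=2$, Proposition \ref{prop:index} excludes $n$. For $N=3$, the element $t$ blocks $6$ with $\xi=5/24$.

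\emph{Suppose $n=8$.} By Lemmas \ref{lem:active}--\ref{lem:field}, there are three possibilities.
\begin{itemize}
\item $(p,N)=(5,24)$. For $m=14$, there are three roots and $b_{8,3}=0$, so $e_{10}=0$. Then $\lambda^{12}\Psi_{12}$ is a nonzero multiple of $\kappa^2$. But $\rho$ of order $6$ has $\kappa\neq0$ and blocks $12$ with $\xi=\pm1/24$.
\item $p=7$. If $N=6$, Proposition \ref{prop:index} excludes $n$. If $N=10$, then $\rho$ of order $4$ blocks $8$ with $\xi=\pm7/48$. Otherwise $m=10$ gives a linear polynomial with two roots.
\item $(p,N)=(11,6)$. For $m=14$, the polynomial is a cubic whose roots sum to $0$, since $b_{10,2}=0$. But the three pairs of order $7$ give roots with sum $3+2\delta=1$.
\end{itemize}

\emph{Suppose $n=10$ and $p\neq5$.} For $p=11$, use Lemma \ref{lem:field}. Otherwise $10$ is not resonant, so $N=6$. For $p=7$, Proposition \ref{prop:index} excludes $n$. For $p\geq17$, $m=14$ gives a quadratic with three roots. For $p=13$, $m=18$ gives three roots while $b_{10,4}=b_{12,3}=0$, so $e_{14}=e_{16}=0$. As $b_{12,2}=0$, it follows that $\lambda^{16}\Psi_{16}$ is a nonzero multiple of $\kappa^3$. But $\rho$ of order $8$ has $\kappa\neq0$ and blocks $16$.

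This proves the claim. Starting from $dh$, we can therefore keep subtracting elements of $W$ to raise the index. Once the index is large, the remainder comes from some $\mu_1\in V$, its index $n$ is $q-1$ or $2q-2$, and we subtract a multiple of $X_q$ or $Y_q$. This step adds to the support only fibers where $\lambda$ has order at most $n+4$. On the other hand, $\Phi_n=h_n\lambda^{-n}$, so by Proposition \ref{prop:poles}(a) the support of $\mu_1$ meets a fiber where $\lambda$ has order $n$. The gaps between possible indices eventually exceed $4$, so the process stops. Thus $dh\in W$, and $\omega_0$ is not involved because it is not exact.\end{proof}

Theorem \ref{thm:cubic} follows. The two fields are $\Gamma$-invariant. At a nonexceptional point, $X_q$ and $Y_q$ record whether these fields lie in $\bF_q$, and the other standard functions vanish. So the indicator of an orbit cannot separate two nonexceptional points with the same fields.\qed

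\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Fix a large absolute constant $q_1$; the constant $q_0$ will be much larger. The \emph{field} of a pair $(A,B)$ in $\SL_2(K)$ is $\bF_p(x^2,y^2,z^2,xyz)$, where $(x,y,z)$ is its trace triple. Call the pair \emph{large} if it is irreducible and nonexceptional, and its field $\bF_{q'}$ has $q'\geq q_1$. By Dickson's classification (see \cite[\S11]{MW}), a large pair in $G$ with field $\bF_q$ generates $G$. ``Almost all'' means all but a proportion $O(q'^{-1/2})$. ``Generic'' means outside any prescribed proper subvariety of bounded degree.

\subsection{Moves inside one handle}

The mapping class group $\mathcal B$ of a one-holed torus is generated by $(A,B)\mapsto(A,BA)$ and $(A,B)\mapsto(AB,B)$. It fixes the matrix $C=[A,B]=ABA^{-1}B^{-1}$, and it contains conjugation by $C$.

Let $(A,B)$ be large with field $\bF_{q'}$. By Lang's theorem, some conjugate $\Fr$ of the $q'$-power map fixes $A$ and $B$ up to sign. After a move in $\mathcal B$, we may assume $\Fr A=A$ and $\Fr B=\epsilon B$ with $\epsilon=\pm1$. Let $\Omega$ be the set of large pairs with field $\bF_{q'}$, commutator $C$, and these same signs. Then $\Omega$ consists of almost all rational points of a form of the irreducible threefold $[A,B]=C$. The two projections of this threefold dominate the quadrics in $\SL_2$ given by
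\begin{equation}\label{eq:quadrics}\tr(A(1-C^{-1}))=0\qquad\text{and}\qquad\tr(B(1-C))=0.\end{equation}

\begin{lemma}\label{lem:inner}The set $\Omega$ lies in one $\mathcal B$-orbit.\end{lemma}

\begin{proof}Let $Z$ be the stabilizer of $C$ in $\PGL_2(\bF_{q'})$. It is the group of rational points of a torus or of the additive group. By Theorem \ref{thm:cubic} and the remark after Lemma \ref{lem:marginal}, $Z$ is transitive on the $\mathcal B$-orbits that meet $\Omega$. Let $Z_0$ be their common stabilizer, and suppose that a nontrivial character $\eta$ of $Z$ kills $Z_0$.

Fix a generator $\lambda$ of $\bF_{q'}^\times$ with $x^2\neq k$. Consider the points with $u^{q'}=\epsilon u$ and $\lambda_y^{q'}=\epsilon\lambda_y$ on the curve
\[u+\kappa/u=\lambda_y+1/\lambda_y.\]
This curve is geometrically irreducible because $\kappa\neq0,1$. Suppose that $y^2\neq k$ and that $\lambda_y$ has the largest possible order, namely $q'-1$ if $\epsilon=1$ and $2(q'-1)$ if not. Take $(A,B)\in\Omega$ with the resulting triple $(x,y,z)$. Then some $(A,BA^i)$ and some $(AB^j,B)$ both have triple $(x,y,z')$. They are therefore conjugate by an element $\zeta\in Z_0$.

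We compute $\zeta$. If $C=\operatorname{diag}(t,t^{-1})$, then $AB=CBA$ gives $A_{12}B_{21}=(tz-z')/k$. So $\zeta$ scales upper right entries by
\[(tz'-z)/(tz-z').\]
This is a nonconstant M\"obius function of $u^2$. It has a simple zero (a double zero if $p=2$) at a point with $y^2=k$, where $\lambda_y$ is a unit. If instead $C=-\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$, then \eqref{eq:quadrics} gives $A_{21}=2x/c$ and $z=xB_{11}-yA_{22}$. So $\zeta$ is translation by $c(z'-z)/(2xy)$, which has a simple pole at $y=0$.

In both cases, Weil's bound shows that $\eta(\zeta)$ times any multiplicative character of $\lambda_y$ sums to $O(\sqrt{q'})$ over our points. So does any nonconstant character of $\lambda_y$ alone. Now sieve over the primes dividing $q'-1$. There are $q'^{1-o(1)}$ points where $\lambda_y$ has the largest order, and $\eta(\zeta)$ sums to $O(q'^{1/2+o(1)})$ over them. This contradicts $\eta(\zeta)=1$.\end{proof}

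\subsection{Moves between handles}

Write the relation satisfied by a surjection as
\[[A,B]D_1\cdots D_r=1.\]
The \emph{pieces} $D_j$ are the matrices $A_i$ and $B_iA_i^{-1}B_i^{-1}$ for $2\leq i\leq g$, followed by the images of the puncture loops, with the central ones last. A \emph{handle} is any pair that occurs as $(A,B)$ for some surjection in the given orbit.

Split the relation as $[A,B]DE=1$, where $D$ is the first piece or the product of the first few. Put $\tilde D=ADA^{-1}$. The identity $[A,B]D=\tilde D[A,D^{-1}B]$ gives a mapping class, the \emph{push} of $D$. It conjugates the pieces in $D$ by $A$, leaves the other pieces fixed, and replaces the handle by
\[\tilde D\,(A,D^{-1}B)\,\tilde D^{-1}.\]
Braid moves bring any piece to the front, either by conjugating it or by conjugating the pieces it passes. So each $D_j$ can be pushed with all other pieces fixed, and the role of $E$ is played by
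\[E_j=D_{j+1}\cdots D_rD_1\cdots D_{j-1}.\]
Also, $A_iB_i$ becomes a piece after a twist. Hence $G$ is generated by $A$, $B$, and the matrices $D\in\{D_j,A_iB_i\}$, which we call \emph{outer generators}. For each of them, $(A,D^{-1}B)$ is a handle. This remains true when $(A,B)$ is moved by $\mathcal B$.

\begin{lemma}\label{lem:large}Every orbit has a large handle.\end{lemma}

\begin{proof}Let $S$ be the set of $\lambda+\lambda^{-1}$ for which $\lambda^2$ has order at most $2q_1$. An irreducible pair with $\tr A\notin S$ is large unless $B$ swaps the two fixed points of $A$.

First suppose that some handle has $\tr A\notin S$. Replacing $B$ by some $D^{-1}B$ if necessary, we may assume that $B$ does not normalize the torus of $A$. If the handle is not large, then it is reducible and nonabelian, so it acts by affine maps fixing $\infty\in\mathbb P^1$. By Euclid's algorithm, we may assume that $B$ is translation by $b\neq0$ and that $A$ has multiplier $a$, still with $\tr A\notin S$. The move $A\mapsto AB$ and conjugation by $C$ shift the finite fixed point $P$ of $A$ by $ab/(1-a)$ and $(a-1)b$. If $p\leq3$, these shifts are independent over $\bF_p$. So for every $p$, the point $P$ takes at least four values. Take an outer generator $D$ that moves $\infty$. The handle $(A,D^{-1}B)$ is large unless $D(P)\in\{P+b,\infty\}$, which excludes at most three values.

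Now suppose that every nonseparating simple loop has trace in $S$. Some handle is nonabelian, since otherwise a noncentral $A$ would commute with $G$. If that handle is reducible, make $A$ a translation and take $D$ moving $\infty$; then $(A,D^{-1}B)$ is irreducible. So we may assume $(A,B)$ is irreducible.

The matrices $B$, $BA$, and $BAB$ span the hyperplane $\tr(\,\cdot\,(1-C))=0$, and their products with $D^{-1}$ have traces in $S$. These three traces determine $D^{-1}$ modulo $K(1-C)$. Since $\det(1-C)\neq0$, the equation $\det D=1$ then leaves at most two choices. So the outer generators take at most $2|S|^3$ values, and $\bF_q$ lies in the quadratic extension of $\bF_p(S)$. This bounds $q$ in terms of $p$.

It remains to bound $p$. We have shown that a subsurface $\Sigma_0$ of bounded complexity, containing our handle, already surjects onto $G$. If $p$ were unbounded, an ultraproduct would give an irreducible representation of a fixed $\pi_1(\Sigma_0)$ in characteristic $0$, which we may take to be complex. Consider the variety of characters that take values in $S$ on all nonseparating simple loops. It is invariant, and by the previous paragraph our character is an isolated point of it. So the character has a finite orbit. By \cite{BGMW}, a semisimple $\SL_2(\mathbb C)$-representation with finite orbit on a surface of positive genus has finite or dihedral image. Then $G$ would be bounded or solvable, which is absurd.\end{proof}

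Call a large handle \emph{maximal} if its field $\bF_{q'}$ is as large as possible in the orbit, and start from such a handle. We may assume that the first $2g-2+n_0$ pieces are noncentral. Indeed, some piece $D$ is noncentral because $C$ is. If $A_i$ and $B_i$ are both central, a push of $D$ around the $i$-th handle makes $B_i$ noncentral, and a twist then makes $A_i$ noncentral.

Let $D$ be noncentral and put $w=1-C^{-1}$. Then
\begin{equation}\label{eq:birational}A\mapsto ADA^{-1}\text{ is generically injective on the projective plane }\tr(Aw)=0.\end{equation}
This is because the fibers lie on the lines $A\cdot K[D]$, and such a line is contained in the plane only if $\tr(ADw)=0$. So the map dominates the conjugacy class of $D$.

Next, by \eqref{eq:quadrics}, $\tr(D^{-1}B)$ vanishes identically only if $D^{-1}\in K(1-C)$. In that case $D-E^{-1}$ is a nonzero scalar, and taking determinants gives $E=-D$. We call $D$ \emph{stuck} if $E=-D$. This requires $\tr C=2-(\tr D)^2$.

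For almost all $(A,B)\in\Omega$, the element $(\tr A)^2$ generates $\bF_{q'}$, and the pushed handle has commutator trace $\tr(\tilde DE)\neq2$. Hence, if $D$ is not stuck, almost all pushes give a maximal handle again.

\begin{lemma}\label{lem:generic}Any three noncentral pieces can be moved to a generic point in the product of their conjugacy classes over $K$, with the other pieces fixed and the handle still maximal.\end{lemma}

\begin{proof}After braid moves, the relation is $CD_1D_2D_3F=1$. If one of the three pieces is not stuck, push it to a generic position. The other two are then not stuck, and we push them in turn. If $D_1$ and $D_2$ are both stuck, then $D_1^2=D_2^2=-C^{-1}$. So $D_2=\pm D_1$, the product $D_1D_2$ is noncentral, and $D_3F$ is central. We can therefore push $D_1D_2$, after which $D_3$ is not stuck.\end{proof}

\begin{lemma}\label{lem:generate}Under the hypotheses of Theorem \ref{thm:main}, a maximal handle generates $G$.\end{lemma}

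\begin{proof}Call $D$ \emph{rational} if $\Fr D=\pm D$. It suffices to find a maximal handle for which all outer generators are rational, since all squared traces of $G$ then lie in $\bF_{q'}$. We first show that
\begin{equation}\label{eq:dichotomy}D\text{ is rational}\qquad\text{or}\qquad\tr E=\pm(\tr D)^{q'}.\end{equation}
By maximality, $\tr(D^{-1}B)^2\in\bF_{q'}$ for almost all $(A,B)\in\Omega$. So one of the two linear forms $\tr((\Fr D^{-1}\mp D^{-1})B)$ vanishes on the second quadric in \eqref{eq:quadrics}. Thus $\pm\Fr D^{-1}=D^{-1}+s(1-C)$ for a scalar $s$. Taking determinants gives $s=0$ or $s(2-\tr C)=\tr E-\tr D$. In the second case, taking traces gives \eqref{eq:dichotomy}.

This settles $g=1$ with $n_0\leq2$. Otherwise $D_1,D_2,D_3$ are noncentral. The functions $\tr E_j$ and $\tr C$ are nonconstant on the product of their classes. By Lemma \ref{lem:generic} and \eqref{eq:dichotomy}, we may assume that all three pieces are rational and that $\tr C\neq2-(\tr D_j)^2$ for $j\leq3$.

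Let $D$ be any other outer generator. One of $D_1$ and $D_3$, call it $D_0$, does not come from the same handle as $D$. We can therefore rewrite the relation as $CD_0DF=1$. Pushing $D_0$ gives a maximal handle with the same $\Fr$. If $D$ is not rational, then \eqref{eq:dichotomy} gives $\tr(F\tilde D_0)=\pm(\tr D)^{q'}$ for generic $\tilde D_0$. So $F$ is central, and $D=\pm(CD_0)^{-1}$ is rational after all.\end{proof}

\subsection{Genus one}

Call $(D_1,\dots,D_r)$ \emph{admissible} if $C=(D_1\cdots D_r)^{-1}$ is the commutator of a generating pair. This holds whenever $\tr C\neq\pm2$. By Lemma \ref{lem:inner}, an admissible tuple determines one orbit. By Lemma \ref{lem:generate}, every orbit arises in this way. This settles $n_0\leq1$.

Fix all pieces but one, $D$, and let $\mathcal D$ be its class in $G$, assumed noncentral. We claim that \emph{if $\tr E\neq\pm\tr D$, then all admissible $D\in\mathcal D$ give the same orbit.} By \eqref{eq:birational}, the pushes of $D$ reach about $q^2/\gcd(2,q-1)$ elements. This is almost all of $\mathcal D$ unless $q$ is odd and $D$ is semisimple, in which case it is about half.

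In that case, let $e_1,e_2$ be eigenvectors of $D$ for $d,d^{-1}$, and let $P_1,P_2$ be those of $\tilde D$. Solving $\tr(Aw)=0$ shows that, up to squares and a constant,
\[\det A=e_1^*(wP_1)\,e_2^*(wP_2)\det(P_1,P_2).\]
So the elements reached come from a double cover of $\mathcal D$, branched along $P_1\in Kw^{-1}e_2$ and $P_2\in Kw^{-1}e_1$. Suppose there were two orbits. Then the halves reached from any two admissible elements would be almost equal or disjoint. By the Lang--Weil bound, all these double covers would be geometrically isomorphic. Hence $Kw^{-1}e_2$ would be a line $KP$ independent of $D$. As $w=1-DE$, this says $P-dEP\in Ke_2$ for every admissible $D$. So $P=dEP$ and $\tr E=\tr D$, a contradiction. This proves the claim, and settles $n_0=2$.

Let $n_0\geq3$, and take two admissible tuples that differ only in three noncentral pieces. By Lemma \ref{lem:generic}, we may move them to a generic pair of tuples. The claim then lets us change one into the other, one piece at a time. For two arbitrary admissible tuples, apply this to the pieces $D_1,D_2,D_j$ for $j=n_0,\dots,3$. At each step we give $D_j$ its target value and choose $D_1,D_2$ to keep the tuple admissible. At the last step we give all three their target values. Only three pieces vary at a time, so the bound on $q$ does not depend on $r$.

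\subsection{Higher genus}

We induct on $g\geq2$. Take two surjections. By Lemma \ref{lem:generate}, each has a generating handle. By Lemma \ref{lem:inner}, we may arrange that in both handles $A$ has the same trace $x$, has order $q-1$, and satisfies $x^2\neq\tr C+2$. The pair $(A,BA^{-1}B^{-1})$ then has triple $(x,x,\tr C)$. It is large with field $\bF_q$, so it generates $G$.

Cut $\Sigma$ along the curve of $A$. We obtain two surjections with the same classes on a surface of genus $g-1$, and $2g+n_0$ is unchanged. By induction, we may assume that they agree. The two original surjections then differ only by $B\mapsto BA_0$, where $A_0$ centralizes $A$. Since $A$ generates its centralizer, this is a power of a Dehn twist.\qed

\section{Proof of Corollary \ref{cor:graph}}\label{sec:cor}

\begin{proof}Here $N=2$. By Proposition \ref{prop:span}, the vertices of type $(q,1)$ form one $\Gamma$-orbit, and those of the other three types $(q,\epsilon)$ together form another. The group $S_4$ of permutations and sign changes permutes the components of the graph. So the centralizer of $\epsilon$ is transitive on the components of type $(q,\epsilon)$. We must show that it equals the stabilizer $H$ of one of them.

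The map $T$ is a transposition times a Vieta involution. Suppose a component contains a point where $\lambda$ has order $d$. If $4\mid d$, then $T^{d/2}$ shows that the component is stable under $(x,-y,-z)$. If $4\nmid d$, then an odd power of $T$ shows that it is stable under an element lying over the transposition of $y$ and $z$. The same holds for the other coordinates. Exactly one of $q\pm1$ is divisible by $4$, and both occur as $d$ for the types $(q,1)$ and $(q,(+,-,-))$.

Let $\epsilon=1$. Then $H$ contains a nontrivial sign change. It also surjects onto $S_3$, because some vertex has $4\nmid d$ in each of its first two coordinates. For $q\equiv1\bmod4$, take $(2,y,y+2\sqrt{-1})$ with $\lambda_y$ of order $q+1$. For $q\equiv3\bmod4$, take $(x,2x/s,x^2/s)$ with $\lambda$ of order $q-1$ and $s=\lambda-\lambda^{-1}$; here $y^2-4=16/s^2$ is a square. Hence $H=S_4$.

Let $\epsilon=(+,-,-)$. Then $H$ contains an element over the transposition of $y$ and $z$. A vertex with $\lambda_y$ of order $2(q+1)$ shows that $H$ also contains a sign change other than $1$ and $\epsilon$. These two elements generate the centralizer of $\epsilon$.

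Finally, let $\chi=(-1)^{(q-1)/2}$. Projection from the origin shows that $(x^q,y^q,z^q)=\epsilon P$ has $q^2+3\chi q$ nonzero solutions if $\epsilon=1$, and $q^2-\chi q$ otherwise. Now let $\mu$ denote the M\"obius function. By inversion, the components of type $(q,\epsilon)$ with $q=p^m$ have sizes
\[b=\sum_{e\mid r}\mu(e)\big(q^{2/e}-\chi q^{1/e}\big)\quad(\epsilon\neq1),\qquad4\sum_{e\mid m}\mu(e)q^{2/e}-3b\quad(\epsilon=1).\]
In each expression the lowest power of $p$ is $q^{1/r}$, and its coefficient is $\pm1$ or $\pm3$.\end{proof}

\begin{thebibliography}{99}

\bibitem{baragar}A. Baragar, \emph{The Markoff equation and equations of Hurwitz}, Ph.D. thesis, Brown University, 1991.

\bibitem{BGMW}I. Biswas, S. Gupta, M. Mj, and J. P. Whang, \emph{Surface group representations in $\SL_2(\mathbb C)$ with finite mapping class orbits}, Geom. Topol. \textbf{26} (2022).

\bibitem{BGS}J. Bourgain, A. Gamburd, and P. Sarnak, \emph{Markoff surfaces and strong approximation: 1}, arXiv:1607.01530.

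\bibitem{bowditch}B. H. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem{CLP}F. Catanese, M. L\"onne, and F. Perroni, \emph{Genus stabilization for the components of moduli spaces of curves with symmetries}, Algebr. Geom. \textbf{3} (2016).

\bibitem{chen}W. Y. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. \textbf{199} (2024).

\bibitem{chen2}W. Y. Chen, \emph{Stable reduction and large Nielsen orbits on generalized Markoff surfaces}, arXiv:2610.16407.

\bibitem{DT}N. M. Dunfield and W. P. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. \textbf{166} (2006).

\bibitem{eddy}J. Eddy, E. Fuchs, M. Litman, D. E. Martin, and N. Tripeny, \emph{Connectivity of Markoff mod-$p$ graphs and maximal divisors}, arXiv:2308.07579.

\bibitem{furusho}H. Furusho, \emph{The $\ell$-adic hypergeometric function and associators}, Tunis. J. Math. \textbf{5} (2023).

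\bibitem{GKM}D. Gallo, M. Kapovich, and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. \textbf{151} (2000).

\bibitem{ihara}Y. Ihara, \emph{Profinite braid groups, Galois representations and complex multiplications}, Ann. of Math. \textbf{123} (1986).

\bibitem{IN}Y. Ihara and H. Nakamura, \emph{On deformation of maximally degenerate stable marked curves and Oda's problem}, J. Reine Angew. Math. \textbf{487} (1997).

\bibitem{jabara}E. Jabara, \emph{Connectivity of Markoff graphs modulo primes}, arXiv:2612.36937.

\bibitem{jiang}M. Jiang, \emph{An explicit uniform connectivity bound for generalized Markoff graphs}, arXiv:2611.24452.

\bibitem{katz}N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem{KN}N. Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

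\bibitem{martin}D. E. Martin, \emph{A new proof of Chen's theorem for Markoff graphs}, arXiv:2502.15960.

\bibitem{martin2}D. E. Martin, \emph{Markoff triples and Nielsen equivalence in $\SL_2(\bF_p)$}, arXiv:2510.07577.

\bibitem{MW}D. McCullough and M. Wanderley, \emph{Nielsen equivalence of generating pairs of $\SL(2,q)$}, Glasg. Math. J. \textbf{55} (2013).

\bibitem{nakamura}H. Nakamura, \emph{Tangential base points and Eisenstein power series}, in Aspects of Galois theory, London Math. Soc. Lecture Note Ser. 256, 1999.

\bibitem{ramanujan}S. Ramanujan, \emph{A proof of Bertrand's postulate}, J. Indian Math. Soc. \textbf{11} (1919).

\bibitem{TWZ}S. P. Tan, Y. L. Wong, and Y. Zhang, \emph{Generalized Markoff maps and McShane's identity}, Adv. Math. \textbf{217} (2008).

\bibitem{weil}A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952).

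\end{thebibliography}

\end{document}
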